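\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\DeclareMathOperator{\codim}{codim}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\lin}{\mathrm{lin}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[A polylogarithmic bound for L-shaped configurations]{A polylogarithmic bound for subsets of $\F_p^n\times\F_p^n$ without L-shaped configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $p$ be an odd prime and $N=p^n$. We prove that a subset of $\F_p^n\times\F_p^n$ with no nontrivial configuration $(x,y),(x,y+z),(x,y+2z),(x+z,y)$ has density $\ll(\log N)^{-c}$, where $c>0$ depends only on $p$. This improves a theorem of Peluse, who obtained a saving of a many-fold iterated logarithm for $p\geq11$. In place of a density-increment iteration, we use a weak regularity lemma on a cubic variety of high rank.
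\end{abstract}
\maketitle

\section{Introduction}

The multidimensional Szemer\'edi theorem of Furstenberg and Katznelson~\cite{FuK} says that dense subsets of $\mathbb{Z}^d$ contain homothetic copies of every finite pattern. Good bounds are known for very few patterns that do not lie on a line. For corners $(x,y),(x,y+z),(x+z,y)$ in an $N\times N$ grid, Shkredov~\cite{Shk} proved that density $(\log\log N)^{-c}$ suffices, and Jaber, Liu, Lovett, Ostuni, and Sawhney~\cite{JLLOS} lowered this to $\exp(-(\log N)^c)$.

Peluse~\cite{Pel} was the first to go beyond three points. She studied \emph{L-shaped configurations}
\begin{equation}\label{Lshape}
(x,y),\ (x,y+z),\ (x,y+2z),\ (x+z,y)
\end{equation}
in $\F_p^n\times\F_p^n$, which are called \emph{nontrivial} when $z\neq0$. With $N=p^n$ and $p\geq11$, she showed that a set with no nontrivial L-shaped configuration has density $\ll1/\log_mN$, where $\log_m$ is the $m$-fold iterated logarithm and $m$ is an enormous constant. Mili\'cevi\'c's recent inverse theorem~\cite{Mil2} removes the main source of the size of $m$, but her iteration loses several logarithms by itself. We prove a bound with a single logarithm, for every odd prime.

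\begin{theorem}\label{main}
For every odd prime $p$ there exists $c>0$ such that the following holds. Let $N=p^n$ with $n\geq1$. If $S\subset\F_p^n\times\F_p^n$ contains no nontrivial L-shaped configuration, then
\[
|S|\ll_p\frac{N^2}{(\log N)^c}.
\]
\end{theorem}

There are only $N^2$ triples $(x,y,z)$ with $z=0$, so Theorem~\ref{main} is a consequence of the following counting result.

\begin{theorem}\label{count}
For every odd prime $p$ there exists $C>0$ such that every $S\subset\F_p^n\times\F_p^n$ of density $\sigma>0$ contains~\eqref{Lshape} for at least $\exp(-(2/\sigma)^C)N^3$ triples $(x,y,z)$.
\end{theorem}

When $p=2$, the configuration~\eqref{Lshape} is just a corner. When $p\geq5$, the map $(x,y)\mapsto y-x$ sends it to a four-term arithmetic progression, so Theorem~\ref{main} contains the bound $r_4(\F_p^n)\ll N/(\log N)^c$ of Green and Tao~\cite{GT4}, apart from the value of $c$.

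In view of~\cite{JLLOS} and the quasipolynomial bounds for progressions in the integers in the preprint~\cite{OAI}, one expects that density $\exp(-(\log N)^c)$ already forces an L-shaped configuration. We do not prove this. Our argument approximates $S$ to within a power of $\sigma$, and this costs a power of $1/\sigma$ in the dimension.

Section~\ref{outline} describes the proof and states its three main components. After some preliminaries in Sections~\ref{prelims} and~\ref{cells}, these are proved in Sections~\ref{lifting},~\ref{control}, and~\ref{pseudo}. Theorem~\ref{count} is deduced in Section~\ref{counting}.

\section{Outline of the proof of Theorem~\ref{main}}\label{outline}

Fix an odd prime $p$ and write $G=\F_p^n$. All constants may depend on $p$, and on nothing else. We identify sets with their indicator functions, and use $\E$ for averages and $e_p(t)$ for $e^{2\pi it/p}$. With $\Delta_hf(x)=f(x)\overline{f(x+h)}$, the Gowers norms are given by $\|f\|_{U^s}^{2^s}=\E\,\Delta_{h_1}\cdots\Delta_{h_s}f(x)$. Distances between probability distributions are total variation distances.

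A \emph{variety of complexity at most $r$} is the common zero set of at most $r$ polynomials of degree at most $3$. For real-valued $f$, let $M_r(f)$ be the largest average of $f$ on a nonempty variety of complexity at most $r$. Let $M_r^{\lin}(f)$ be its largest average on an affine subspace of codimension at most $r$.

\subsection{A review of Peluse's argument}

Following Shkredov, Peluse finds successive density increments on sets of the form
\[
\{(x,y):B(y)C(x+y)D(2x+y)\Phi(x,y)=1\},
\]
where every nonempty column of $\Phi$ is an affine subspace. After each increment, $B,C,D$, and $\Phi$ must be made pseudorandom. This is expensive for two reasons. First, the required accuracy is a power of the densities of these sets, and is therefore at best exponentially small in $1/\sigma$. Second, polynomial obstructions are removed by passing to a subspace on which they are constant, which replaces the dimension by a small power of itself each time.

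\subsection{An outline of our argument}

For $i=0,1,2$, the linear form $(x,y)\mapsto y+ix$ takes the same value at $(x,y+iz)$ and at $(x+z,y)$. So, as in the weak regularity lemma of Frieze and Kannan~\cite{FrK}, the copy of $S$ at $(x+z,y)$ can be replaced by a function of three \emph{labels} $\lambda_i(y+ix)$, each having $\sigma^{-O(1)}$ bits. What remains is a combination of counts of three-term progressions in the columns. These counts are governed by a few linear forms $t=\phi_x(y)$.

Suppose that $\lambda_0,\lambda_1,\lambda_2$, and the Fourier data of the columns are nearly independent. Then the number of L-shaped configurations becomes an average of a product of four conditional expectations of $S$. At most points of $S$ all four are $\gg\sigma$, and the cap set theorem gives the lower bound $\sigma^{O(1)}$. Products of conditional expectations were used in this way for corners by Chu~\cite{Chu} and Mandache~\cite{Man}. Since the main term is a power of $\sigma$, we need independence only up to a power of $\sigma$, even though the labels take exponentially many values. This avoids the first expense above.

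The obstructions to independence include cubic polynomials $P$, for which $P(y)-2P(y+x)+P(y+2x)$ is affine in $y$. We show that every obstruction is detected by a variety of polynomially bounded complexity, and we remove them by an entropy argument. To avoid the second expense, we remain on the variety and do not pass to a subspace of it. The analysis is done on random affine subspaces contained in the variety, and any obstruction found there is lifted back.

Two of our components are modeled on ideas from~\cite{OAI}. Theorem~\ref{comparison} is in the spirit of the shift comparison theorem there. That paper also returns increments from sampled boxes to polynomial cells, with costs that are triangular in the degree. It works in the integers, and we use none of its results.

\subsection{Key intermediate results}

The first result is a one-sided bound for sparse averages, whose cost is polylogarithmic in their size.

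\begin{theorem}[Control by varieties]\label{comparison}
There is a constant $C_1\geq1$ such that the following holds. Let $K\geq2$, let $c_1,c_2\in\F_p$ be distinct and nonzero, and let $f:G\to[-1,1]$ and $J_1,J_2:G\to[0,1]$. For each $x\in G$, let $W_x\subset G$ be an affine subspace or the empty set. Set
\[
\Omega(x,y)=J_1(y+c_1x)J_2(y+c_2x)W_x(y).
\]
Then, with $r=K^{C_1}$,
\[
\E_{x,y}f(y)\Omega(x,y)\leq\Big(M_r(f)+\frac1K\Big)\E\,\Omega+e^{-K}.
\]
\end{theorem}

A \emph{form} is a homogeneous element $F$ of $\F_p[X_1,\dots,X_n]$ of degree $s\in\{2,3\}$; we allow zero in either degree. Its \emph{entries} at $(v_1,\dots,v_k)\in G^k$ are the coefficients in the formal expansion
\[
F(t_1v_1+\dots+t_kv_k)=\sum_{|\alpha|=s}F_\alpha(v_1,\dots,v_k)t^\alpha.
\]
The entry $\widetilde F=F_{(1,\dots,1)}$ is symmetric and multilinear, and is the $s$-fold additive difference of $F$. For cubic $F$ we have $F_{21}(x,y)=\frac12\widetilde F(x,x,y)$.

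\begin{definition}
A \emph{system} is a subspace $V\leq G$ together with a list of forms. Its \emph{weight} is the number of quadratic forms plus three times the number of cubic forms, and its \emph{codimension} is $\codim V$. It is \emph{$m$-regular} if
\[
\E_{h_1,\dots,h_s\in V}\,e_p(\widetilde F(h_1,\dots,h_s))\leq\exp(-m^5)
\]
for $s=2,3$ and every nontrivial linear combination $F$ of its forms of degree $s$. A system partitions $G\times G$ into \emph{cells}
\[
\cC=\{(x,y)\in(x_0+V)\times(y_0+V):F_\alpha(x,y)=F_\alpha(x_0,y_0)\text{ for all listed $F$ and all }\alpha\}.
\]
A cell is always considered together with its system, and we put
\[
X_\cC=\{y\in y_0+V:F(y)=F(y_0)\text{ for all listed }F\}.
\]
\end{definition}

\begin{definition}
A \emph{frame} of an $m$-regular cell $\cC$ is a tuple $\theta=(x,y,u_1,\dots,u_m)\in\cC\times V^m$ at which, for every listed form, all entries involving some $u_i$ vanish. Frames are chosen uniformly at random. For $a\in\F_p^m$ we write $a\cdot u=\sum a_iu_i$, and for a function $f$ on $G$ we define $f_\theta$ on $\F_p^m$ by $f_\theta(b)=f(y+b\cdot u)$.
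\end{definition}

All the points $(x+a\cdot u,y+b\cdot u)$ lie in $\cC$. The distribution of $\theta$ is unchanged if $(x,y)$ is replaced by this point, for fixed $a,b$, or if $u$ is transformed by a fixed element of $\mathrm{GL}_m(\F_p)$. We call this \emph{frame invariance}.

\begin{lemma}[Lifting]\label{lift}
There is a constant $C_2\geq1$ such that the following holds. Let $K\geq2$, $r\leq K$, and $m\geq K^{C_2+1}$. Let $\cC$ be an $m$-regular cell of weight at most $K$, let $f:G\to[-1,1]$, and let $\mu\in[-1,1]$. Suppose that
\[
\PP_\theta\big(M_r(f_\theta)>\mu+1/K\big)\geq e^{-K}.
\]
Then there are a variety $Y$ of complexity at most $2r$ and an affine subspace $W$ of codimension at most $K^{C_2}$ such that
\[
\E_{y\in X_\cC}(f(y)-\mu)Y(y)W(y)\geq\exp(-K^{C_2}).
\]
\end{lemma}

It is essential that the complexity of $Y$ does not depend on the weight of $\cC$.

A \emph{labeling of length $k$} consists of signs $\epsilon_1,\dots,\epsilon_k$ and maps $\lambda_i=(\lambda_{i,1},\dots,\lambda_{i,k}):G\to\{0,1\}^k$ for $i=0,1,2$. The labels of a point $(x,y)$ are the $\lambda_i(y+ix)$. Given $\eta>0$, we associate to a labeling the function
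\[
S^\sharp(x,y)=\eta\sum_{j=1}^k\epsilon_j\prod_{i=0}^2\lambda_{i,j}(y+ix).
\]

\begin{lemma}[Regularity with independent labels]\label{regularity}
Let $S\subset G\times G$ have density $\sigma$, and let $0<\eta\leq\sigma/4$ and $B\geq1/\eta$. There exist an integer $m$ with $B\leq m\leq B^{O(1)}$, an $m$-regular cell $\cC$ of weight at most $m$ and codimension at most $B^{O(1)}$, and a labeling of length $k\leq\eta^{-3}$, such that:
\begin{enumerate}
\item $\E_\cC S\geq3\sigma/4$.
\item For all $U_0,U_1,U_2:G\to[0,1]$, we have $\E_{(x,y)\in\cC}(S-S^\sharp)(x,y)\prod_{i=0}^2U_i(y+ix)=O(\eta)$.
\item $\E_\theta(S-S^\sharp)(x+u_1,y)\prod_{i=0}^2S(x,y+iu_1)=O(\eta)$.
\item Let $\tau=\tau(\theta,a)$ be any function taking at most $e^B$ values, and let $\phi_{\theta,a}:\F_p^m\to\F_p^q$ be any linear maps, where $q\leq B$. Choose $\theta$ and $a,b\in\F_p^m$ uniformly and independently. Let $\lambda_0,\lambda_1,\lambda_2$ denote the labels of $(x+a\cdot u,y+b\cdot u)$, and put $t=\phi_{\theta,a}(b)$. Then the joint distribution of $\lambda_0,\lambda_1,\lambda_2$, and $(\tau,t)$ is within $O(1/B)$ of the product of these four marginals.
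\end{enumerate}
\end{lemma}

\section{Additional preliminaries}\label{prelims}

We use Warning's theorem~\cite{War}, by which a nonempty variety of complexity at most $r$ has density at least $p^{-3r}$, and four other known results.

\begin{theorem}\label{inverse}
Let $s\in\{1,2,3\}$, and let $f:G\to\mathbb{C}$ be $1$-bounded with $\|f\|_{U^{s+1}}\geq\delta$. Then some polynomial $P:G\to\F_p$ of degree at most $s$ satisfies $|\E\,fe_p(-P)|\geq\exp(-\log^{O(1)}(10/\delta))$.
\end{theorem}

The case $s=1$ is Fourier analysis, the case $s=2$ holds with polynomial bounds~\cite{GGMT}, and the case $s=3$ is due to Mili\'cevi\'c~\cite[Theorem 1]{Mil1}. His theorem gives a non-classical cubic $P:G\to\mathbb{R}/\mathbb{Z}$, which is classical up to a constant when $p\geq5$. When $p=3$, the function $3P$ has degree at most $1$~\cite[Lemma 1.7]{TZ}, so $P$ is classical up to a constant on each coset of some hyperplane. Choosing a coset and expanding its indicator function into characters gives the stated version.

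\begin{theorem}\label{rank}
Let $s\in\{2,3\}$, and let $T:V_1\times\dots\times V_s\to\F_p$ be multilinear with $\E\,e_p(T)\geq\delta$. Then $T$ vanishes on a product of subspaces $V_i'\leq V_i$ of codimension $O(\log(2/\delta))$.
\end{theorem}

For $s=2$ this is linear algebra. For $s=3$ it is the linear bound for slice rank in terms of analytic rank; see~\cite{CM,Lam}.

A nonempty subset $A$ of an affine space is \emph{$(\ve,r)$-spread} if its density on every affine subspace of codimension at most $r$ is at most $1+\ve$ times its overall density. We write $\mu_A=A/\E A$, and normalize convolutions and $L^k$-norms by averages.

\begin{theorem}[Kelley and Meka, {\cite[Section 2]{KM}}]\label{KM}
There is a constant $C$ such that the following holds for $D,k\geq2$ and $0<\ve\leq1/20$. If $A,B\subset G$ have density at least $e^{-D}$ and are $(\ve,(Dk/\ve)^C)$-spread, then $\|\mu_A*\mu_B-1\|_k\ll\ve$.
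\end{theorem}

Put $\Lambda_3(g_0,g_1,g_2)=\E_{t,z}g_0(t)g_1(t+z)g_2(t+2z)$. The next result is the counting form of the cap set theorem of Ellenberg and Gijswijt~\cite{EG}, and is a special case of the removal lemma of Fox and Lov\'asz~\cite{FL}.

\begin{theorem}\label{capset}
There is a constant $C_0\geq1$ such that $\Lambda_3(A,A,A)\gg(\E A)^{C_0}$ for all $q$ and all $A\subset\F_p^q$.
\end{theorem}

We finish with two elementary lemmas. The first discards equations that a function cannot detect.

\begin{lemma}\label{select}
Let $Z$ be a finite set, and suppose that $g:Z\to[-1,1]$ and $\pi:Z\to\F_p^r$ satisfy $\E\,g1_{\pi=0}\geq\delta$. Then there is a tuple $\pi'$ of at most $r$ linear combinations of the components of $\pi$ such that $\E\,g1_{\pi'=0}\geq\delta/2$ and $|\E\,ge_p(\pi_i')|\geq\delta/2$ for every $i$.
\end{lemma}
\begin{proof}
Let $U$ be the span of those $\xi\in\F_p^r$ with $|\E\,ge_p(\xi\cdot\pi)|\geq\delta/2$. Then
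\[
\delta\leq\E_\xi\E\,ge_p(\xi\cdot\pi)\leq p^{-r}|U|\,\E\,g1_{\pi\in U^\perp}+\delta/2.
\]
Take $\pi_i'=\xi_i\cdot\pi$, where the $\xi_i$ are a basis of $U$ chosen from the spanning set.
\end{proof}

\begin{lemma}\label{cover}
Let $\Xi$ be an event of probability at least $\delta$, and let $\mathcal A_1,\dots,\mathcal A_r$ be families of events. Suppose that, for each $i$, every subset of $\Xi$ of probability at least $\delta/2r$ meets some member of $\mathcal A_i$ in probability at least $\delta'$. Then $\PP(\Xi\cap A_1\cap\dots\cap A_r)\geq\delta(\delta')^r/2$ for some $A_i\in\mathcal A_i$.
\end{lemma}
\begin{proof}
For each $i$, greedily choose at most $1/\delta'$ members of $\mathcal A_i$ that cover $\Xi$ apart from a set of probability $\delta/2r$. Now apply the pigeonhole principle.
\end{proof}

\section{Pseudorandomness of cells}\label{cells}

We first split a cell into regular ones. This is a version of the regularization of polynomial factors in~\cite{GTpoly}, arranged so that the weight does not grow.

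\begin{lemma}\label{split}
Let $m\geq1$. A cell with $d$ cubic forms, weight $w$, and subspace $V$ is a disjoint union of $m$-regular cells, each with at most $d$ cubic forms, weight at most $w$, and codimension at most $\codim V+O(wm^5)$.
\end{lemma}
\begin{proof}
Suppose that the combination $F$ violates regularity. Exchanging $F$ for a listed form that occurs in it does not change the cells. By Theorem~\ref{rank}, $\widetilde F$ vanishes on a subspace $V'$ of codimension $O(m^5)$ in $V$. If $F$ is quadratic, then all its entries vanish on $V'\times V'$. If $F$ is cubic, then $F_{21}$ and $F_{12}$ vanish there, so $F$ is additive on $V'$. After replacing $V'$ by the kernel of $F$, all entries again vanish on $V'\times V'$.

Split the cell along the products $(x_1+V')\times(y_1+V')$. For $(x,y)$ in such a product, put $v=t_1x+t_2y$ and $v_1=t_1x_1+t_2y_1$. Then $F(v-v_1)=0$ as a polynomial in $t_1,t_2$. In the quadratic and cubic cases, respectively, this says that
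\[
F(v)=\widetilde F(v,v_1)-F(v_1),\qquad F(v)=t_1F_{21}(v,x_1)+t_2F_{21}(v,y_1)-\tfrac12\widetilde F(v,v_1,v_1)+F(v_1).
\]
So the entries of $F$ at $(x,y)$ are determined by the values of at most three linear forms at $x$ and $y$, together with, in the cubic case, the entries of the quadratic forms $F_{21}(\cdot,x_1)$ and $F_{21}(\cdot,y_1)$. Delete $F$, add these quadratic forms if $F$ is cubic, and intersect $V'$ with the kernels of the linear forms. Our piece is a union of cells of the new system, whose weight is $w-1$. The lemma follows by induction on $w$.
\end{proof}

For the rest of this section, fix an $m$-regular system of weight $w\leq m$, where $m\geq4$. Let $Z$ be a product of $k\leq m+2$ cosets of $V$. A \emph{combination of entries} is a function
\[
R(v)=\sum_\alpha F^{(\alpha)}_\alpha(v)
\]
on $Z$, where $F^{(\alpha)}$ is a linear combination of the listed forms of degree $|\alpha|$. For $\gamma\in\F_p^k$, a function on $Z$ is \emph{$\gamma$-invariant} if it is unchanged by translation by $\gamma h=(\gamma_1h,\dots,\gamma_kh)$ for all $h\in V$. We write $\be_i$ for the coordinate vectors.

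\begin{lemma}\label{expsum}
Let $s$ be the largest $|\alpha|$ with $F^{(\alpha)}\neq0$. Let $\gamma^1,\dots,\gamma^s\in\F_p^k$ satisfy
\[
F:=\sum_{i_1,\dots,i_s}\gamma^1_{i_1}\cdots\gamma^s_{i_s}F^{(\be_{i_1}+\dots+\be_{i_s})}\neq0.
\]
If each $b_j$ is $1$-bounded and $\gamma^j$-invariant, then $|\E_Z\,b_1\cdots b_se_p(R)|\leq\exp(-m^5/8)$.
\end{lemma}
\begin{proof}
The difference of $R$ along $\be_{i_1}h_1,\dots,\be_{i_s}h_s$ is $\widetilde{F^{(\alpha)}}(h_1,\dots,h_s)$, where $\alpha=\be_{i_1}+\dots+\be_{i_s}$. By multilinearity, the difference along $\gamma^1h_1,\dots,\gamma^sh_s$ is $\widetilde F(h_1,\dots,h_s)$. Hence $s$ applications of the Cauchy--Schwarz inequality bound the $2^s$-th power of the modulus of the average by $\E_{V^s}e_p(\widetilde F)\leq\exp(-m^5)$.
\end{proof}

\begin{lemma}\label{equi}
Let $\cN\subset Z$ be a nonempty set defined by prescribing all entries of all listed forms, and let $E\leq wk^3$ be the number of these entries. Then $\cN$ has density $p^{-E}(1+O(p^{-m}))$ in $Z$. For $I\subset\{1,\dots,k\}$, let $\cN_I$ be the set of $(v_i)_{i\in I}$ satisfying those conditions that involve only these variables. Then the uniform distribution on $\cN$ projects to within $O(p^{-m})$ of the uniform distribution on $\cN_I$.
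\end{lemma}
\begin{proof}
Let $b$ be a $1$-bounded function of $(v_i)_{i\in I}$. Expand into characters the $E'$ conditions that involve a variable outside $I$. Each nontrivial character is a constant times $e_p(R)$, where $R$ has an entry of top degree involving some $v_j$ with $j\notin I$. As $b\cN_I$ is $\be_j$-invariant, Lemma~\ref{expsum}, applied with the coordinate directions of that entry, gives
\[
\E_Z\,b\cN=p^{-E'}\E_Z\,b\cN_I+O(\exp(-m^5/8)).
\]
Since $E=O(m^4)$, the first claim follows on taking $I=\emptyset$. The second follows on comparing a general $b$ with $b=1$.
\end{proof}

In particular, for a random frame of $\cC$, the distributions of $(x,y)$ and $y$ are within $O(p^{-m})$ of uniform on $\cC$ and $X_\cC$.

\begin{lemma}\label{localnorm}
Let $0\leq s\leq3$, and let $g$ be $1$-bounded and supported on $X_\cC\subset y_0+V$. Then
\[
\E_\theta\|g_\theta\|_{U^{s+1}}^{2^{s+1}}\ll p^{O(w)}\|g\|_{U^{s+1}(y_0+V)}^{2^{s+1}}+p^{-m}.
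\]
\end{lemma}
\begin{proof}
We may assume that $m$ is large. Any $s+1$ uniformly random vectors of $\F_p^m$ are linearly independent with probability $1-O(p^{-m})$. So, by frame invariance and Lemma~\ref{equi}, the left side is within $O(p^{-m})$ of the average of $\Delta_{h_1}\cdots\Delta_{h_{s+1}}g(y)$ over the set $\cN$ of $(y,h)\in X_\cC\times V^{s+1}$ at which all entries involving $h$ vanish. This set has density $\gg p^{-O(w)}$ in $Z=(y_0+V)\times V^{s+1}$.

Give $y$ the index $0$, and call $\alpha$ \emph{repeated} if $\alpha_i\geq2$ for some $i\geq1$. Suppose that $y+\omega\cdot h\in X_\cC$ for all $\omega\in\{0,1\}^{s+1}$. By inclusion--exclusion, for each listed $F$ and nonempty $I\subset\{1,\dots,s+1\}$, the entries $F_\alpha(y,h)$ with $\{i\geq1:\alpha_i>0\}=I$ sum to zero. At most one of these $\alpha$ is not repeated. Thus, on the support of the function being averaged, $\cN$ is defined by the vanishing of the repeated entries alone.

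Expand those conditions into characters $e_p(R)$. The term $R=0$ gives the Gowers norm of $g$. If $R\neq0$, then among the $\alpha$ of top degree with $F^{(\alpha)}\neq0$ choose one with $\alpha_0$ maximal. Write $\alpha=2\be_i$ or $\alpha=2\be_i+\be_j$ with $i\geq1$. Apply Lemma~\ref{expsum} with the directions $\be_i$, $\be_i-\be_0$, and, in the second case, $\be_j$. The form appearing there is $F^{(\alpha)}-F^{(\alpha-\be_i+\be_0)}=F^{(\alpha)}\neq0$. The vertices $y+\omega\cdot h$ with $\omega_i=0$ are $\be_i$-invariant, and the others are $(\be_i-\be_0)$-invariant. So the term is at most $\exp(-m^5/8)$, which proves the lemma.
\end{proof}

\section{Lifting from frames}\label{lifting}

\begin{proof}[Proof of Lemma~\ref{lift}]
Call a quantity \emph{large} if it is at least $\exp(-K^{O(1)})$, and a set of frames large if its probability is. The implied constants will not depend on $C_2$. We choose $C_2$ last, so that errors $O(p^{-m})$ are negligible beside every large quantity that occurs.

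For $\psi:G\to[-1,1]$, let $\mathsf P(s,r,\psi)$ be the following statement: for a large set $\Xi$ of frames $\theta$, there are an affine subspace $W_\theta\subset\F_p^m$ and a tuple $\pi_\theta$ of at most $r$ polynomials of degree at most $s$ such that
\begin{equation}\label{localtest}
\E_b\,\psi_\theta(b)W_\theta(b)1_{\pi_\theta(b)=0}\quad\text{is large.}
\end{equation}
By the hypothesis and Warning's theorem, $\mathsf P(3,r,(f-\mu)/2)$ holds.

We claim that, for $1\leq s\leq3$ and $r\leq K^{O(1)}$, the statement $\mathsf P(s,r,\psi)$ implies $\mathsf P(s-1,r,\psi1_{Q=c})$ for some tuple $Q$ of at most $r$ polynomials on $G$ of degree at most $s$ and some constant vector $c$. We also claim that, when $s=1$, the property $W_\theta=\F_p^m$ is preserved.

Apply Lemma~\ref{select} to $\psi_\theta W_\theta$, and shrink $\Xi$ so that all the new tuples $\pi_\theta$ have the same length. Then~\eqref{localtest} still holds. Expanding $W_\theta$ into characters gives linear forms $\ell_{\theta,i}$, which are zero if $W_\theta=\F_p^m$, such that $|\E\,\psi_\theta e_p(\pi_{\theta,i}+\ell_{\theta,i})|$ is large for each $i$.

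Fix $i$ and a large set $\Xi'\subset\Xi$. Put
\[
\chi(\theta,b)=\Xi'(\theta)\zeta_\theta\,e_p\big(\pi_{\theta,i}(b)+\ell_{\theta,i}(b)\big),
\]
with $|\zeta_\theta|=1$ chosen so that $\E_{\theta,b}\,\psi_\theta\chi$ is large. Let $g(v)$ be the conditional expectation of $\chi$ given $y+b\cdot u=v$, and let it be zero if this event is empty. Then $g$ is $1$-bounded and supported on $X_\cC$. As $\E_\theta\psi(y)g(y)$ is large, so is
\[
\E_\theta|g(y)|^2=\E_{\theta,b}\,\overline{g_\theta(b)}\chi(\theta,b)\leq\E_\theta\|g_\theta\|_{U^{s+1}}.
\]
By Lemma~\ref{localnorm} and Theorem~\ref{inverse}, there is a polynomial $P$ of degree at most $s$ for which $|\E_{y_0+V}\,ge_p(-P)|$ is large. The average over $X_\cC$ is at least as big. By Lemma~\ref{equi}, the quantity
\[
|\E_\theta\,g(y)e_p(-P(y))|=|\E_{\theta,b}\,\chi e_p(-P_\theta)|
\]
is therefore large. Thus $|\E\,e_p(\pi_{\theta,i}+\ell_{\theta,i}-P_\theta)|$ is large for a large set of $\theta\in\Xi'$.

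Lemma~\ref{cover} now gives one tuple $Q$ such that, for a large set of $\theta\in\Xi$, the quantity $|\E\,e_p(\pi_{\theta,i}+\ell_{\theta,i}-(Q_i)_\theta)|$ is large for every $i$. Suppose that $s\geq2$. By the monotonicity of the Gowers norms, Theorem~\ref{rank} applies to the $s$-fold differences of these polynomials. It yields a subspace $U_\theta$ of codimension $K^{O(1)}$ on whose cosets $\pi_\theta-Q_\theta$ has degree at most $s-1$. If $s=1$, then the polynomials are constant, and we take $U_\theta=\bigcap_i\ker\ell_{\theta,i}$.

Split~\eqref{localtest} according to the coset of $U_\theta$ and the value $c$ of $Q_\theta$. One piece has a large contribution, and we may pass to a large set of $\theta$ with the same $c$. On this piece, the condition $\pi_\theta=0$ reads $(\pi_\theta-Q_\theta)+c=0$, which has degree at most $s-1$. This proves both claims.

Apply the claim with $s=3$ and then $s=2$, which produces a variety $Y$ of complexity at most $2r$. By~\eqref{localtest}, each remaining $W_\theta$ has codimension $K^{O(1)}$. Append its equations to $\pi_\theta$, replace $W_\theta$ by $\F_p^m$, and apply the claim with $s=1$. We obtain an affine subspace $W$ of codimension $K^{O(1)}$ such that $\psi=\frac12(f-\mu)YW$ has $\E_b\psi_\theta(b)$ large for a large set of $\theta$. On the other hand, Lemma~\ref{localnorm} with $s=0$ and $g=\frac12(\psi-\E_{X_\cC}\psi)X_\cC$ gives
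\[
\E_\theta|\E_b\psi_\theta(b)-\E_{X_\cC}\psi|^2\ll p^{-m}.
\]
Hence $\E_{X_\cC}\psi$ is large, as required.
\end{proof}

\section{Control by varieties}\label{control}

We prove Theorem~\ref{comparison} through three special cases, each with its own constant $C_1$:
\begin{itemize}
\item[$(\mathsf S_1)$] $J_2=1$, and every $W_x$ is $\emptyset$ or $G$;
\item[$(\mathsf S_1^+)$] $J_2=1$;
\item[$(\mathsf S_2)$] every $W_x$ is $\emptyset$ or $G$.
\end{itemize}
Writing $(\mathsf S_2^+)$ for the general case, we show $(\mathsf S_1)$ and then $(\mathsf S_1)\Rightarrow(\mathsf S_1^+)\Rightarrow(\mathsf S_2)\Rightarrow(\mathsf S_2^+)$.

\subsection{Three linear forms}

The following lemma is a variant of the pseudorandomization of product sets in~\cite{JLLOS}.

\begin{lemma}\label{flatten}
Let $k\geq K\geq2$. Suppose that $g:G\times G\to[-1,1]$ and $J_1,J_2:G\to[0,1]$ satisfy $\E_{a,b}\,g(a,b)J_1(a)J_2(b)\geq e^{-K}$. Then there are a subspace $V$ of codimension $k^{O(1)}$, points $a_0,b_0\in G$, and functions $\nu_1,\nu_2:V\to[0,e^{O(K^2)}]$ of mean $1$ such that
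\[
\E_{a,b\in V}\,g(a_0+a,b_0+b)\nu_1(a)\nu_2(b)\geq e^{-K}/4\qquad\text{and}\qquad\|\nu_1*\nu_2-1\|_k\leq1/k.
\]
\end{lemma}
\begin{proof}
By bilinearity we may assume that $J_1,J_2$ are sets. Write $g(A,B)$ for the mean of $g$ on $A\times B$. Put $\delta=e^{-K}/10$, $\ve=c/k$, and $r=k^C$, with $c$ small and $C$ large. By repeated density increments, a set of density at least $\beta$ in an affine space is $(\ve,r)$-spread, and of density at least $\beta$, in some affine subspace of codimension $O(r\ve^{-1}\log(1/\beta))$. Removing such pieces one at a time partitions any set into spread pieces and a remainder of density less than $\beta$. We call $\beta$ the threshold.

We work in rounds, starting with $(J_1,J_2)$. At the start of a round we have sets $A,B$, of densities $\alpha,\beta$ in cosets of a common subspace, with $\rho:=g(A,B)\geq e^{-K}$.

Partition $A$ into $(\ve,r')$-spread pieces with threshold $\delta\alpha$, where $r'$ is specified below. Some piece $A'$, of density $\alpha'$ in a coset of a subspace $V'$, has $g(A',B)\geq0.9\rho$. Next, within each coset of $V'$, partition $B$ into $(\ve,r)$-spread pieces with threshold $\delta\beta$. Some piece $B'$, in a coset of $V''\leq V'$, has $g(A',B')\geq0.8\rho$. The codimension of $V''$ in $V'$ is $O(r\ve^{-1}\log(1/\delta\beta))$, and we choose $r'$ to exceed this bound by $r$.

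Now split $A'$ along the cosets of $V''$. Every part has density at most $(1+\ve)\alpha'$, even on affine subspaces of a further codimension $r$. Call a part \emph{full} if its density is at least $(1-10\ve)\alpha'$. Full parts are $(20\ve,r)$-spread. By Markov's inequality, the other parts make up at most $1/11$ of $A'$. If a full part $A''$ has $g(A'',B')\geq\rho/4$, we stop. Otherwise, the full parts contribute at most $\rho/4$ to $g(A',B')$, and the parts of density less than $\delta\alpha'$ contribute at most $\rho/10$. So one of the remaining parts $A''$ has $g(A'',B')\geq4\rho$, and we start a new round with $(A'',B')$.

Since $g\leq1$, there are $O(K)$ rounds. Each multiplies the densities by at least $\delta^2$, so they remain at least $e^{-O(K^2)}$, and the total codimension is $k^{O(1)}$. Take $\nu_1,\nu_2$ to be the translated, normalized indicator functions of the final $A'',B'$, and apply Theorem~\ref{KM}.
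\end{proof}

\begin{corollary}\label{three}
For $K\geq2$ there is $r=K^{O(1)}$ such that all $g,J_1,J_2:G\to[0,1]$ satisfy
\[
\E_{a,b}\,g(a+b)J_1(a)J_2(b)\leq(1+1/K)M_r^{\lin}(g)\,\E J_1\,\E J_2+e^{-K}.
\]
\end{corollary}
\begin{proof}
Suppose not, and put $\mu=(1+1/K)M_r^{\lin}(g)$, so that $\mu<1$. Apply Lemma~\ref{flatten} to $g(a+b)-\mu$ with $k=CK^2$. If $r$ is at least the codimension bound there, then $D=\nu_1*\nu_2$ satisfies
\[
e^{-K}/4\leq\E_{v\in V}\,g(a_0+b_0+v)D(v)-\mu\leq\E\,D1_{D>1+1/K}\leq e^{O(K^2)}(K/k)^k.
\]
This is false for large $C$.
\end{proof}

Taking $g=(f+1)/2$, $a=y+c_1x$, and $b=-c_1x$, with $2K$ in place of $K$, proves $(\mathsf S_1)$.

\subsection{Removing the subspaces $W_x$}

\begin{lemma}\label{absorb}
Let $K\geq2$ and $g(x,y)=\prod_{j=0}^2g_j(y+c_jx)$, where the $c_j$ are distinct and $g_j:G\to[-1,1]$. Suppose that $\E_{x,y}\,g(x,y)W_x(y)\geq e^{-K}$, where each $W_x$ is an affine subspace or empty. Then there are a set $H\subset G$ and a cell $\cC$ of weight and codimension $K^{O(1)}$ such that $\E_{(x,y)\in\cC}\,g(x,y)H(x)\geq\exp(-K^{O(1)})$.
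\end{lemma}
\begin{proof}
Again, \emph{large} means at least $\exp(-K^{O(1)})$. For a large set of $x$ we have $\E_y\,gW_x\geq e^{-K}/2$, which forces $\codim W_x\leq K+1$. By Lemma~\ref{select}, we may modify these $W_x$ so that, for some fixed $r\leq K+1$ and all $x$ in a large set $\Xi$,
\[
W_x=\{y:\xi_i(x)\cdot y=t_i(x)\text{ for }1\leq i\leq r\},
\]
and $\E_y\,gW_x$ and all the $|\E_y\,g(x,y)e_p(\xi_i(x)\cdot y)|$ are large.

Fix $\xi=\xi_i$ and a large set $\Xi'\subset\Xi$. We claim that there are a cubic form $F$, a quadratic form $Q$, and a subspace $V$ of codimension $K^{O(1)}$ such that, for a large set of $x\in\Xi'$,
\begin{equation}\label{algebraic}
\xi(x)\cdot y=F_{21}(x,y)+Q_{11}(x,y)\qquad\text{for all }y\in V.
\end{equation}
For a suitable $1$-bounded $\zeta$ supported on $\Xi'$, the quantity
\[
L(g_0,g_1,g_2)=\E_{x,y}\,\zeta(x)e_p(\xi(x)\cdot y)\prod_jg_j(y+c_jx)
\]
is large. For arbitrary $1$-bounded complex functions $g_j$ and each $l$, we have
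\[
|L|^2\leq\E_h\Big|\E_{x,y}\,e_p(-\xi(x)\cdot h)\prod_j\Delta_hg_j(y+c_jx)\Big|\leq\E_h\|\Delta_hg_l\|_{U^3}\leq\|g_l\|_{U^4}^2.
\]
The middle step is the usual bound, by three applications of Cauchy--Schwarz, for four pairwise independent linear forms. Write $L(g_0,g_1,g_2)=\E\,g_0g^*$, where $g^*$ is $1$-bounded and does not depend on $g_0$. Then $L(\overline{g^*},g_1,g_2)=\E|g^*|^2$ is large, and hence so is $\|g^*\|_{U^4}$. By Theorem~\ref{inverse}, $|L|$ stays large when $g_0$ is replaced by some cubic phase. Do the same for $g_1$ and $g_2$. We obtain $R(x,y)=\sum_jP_j(y+c_jx)$, with $\deg P_j\leq3$, such that $|\E_y\,e_p(R(x,y)+\xi(x)\cdot y)|$ is large for a large set of $x\in\Xi'$.

Let $T(v,h,h')$ be the threefold difference of $R$ along $v\in G\times G$, $(0,h)$, and $(0,h')$. It is trilinear, and
\[
\E\,e_p(T)=\PP_{h,h'}\big(T(\cdot,h,h')=0\big)\geq\E_x\|e_p(R(x,\cdot))\|_{U^2}^4
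\]
is large. By Theorem~\ref{rank}, $T$ vanishes on $(V'\times V')\times V'\times V'$ for some $V'$ of codimension $K^{O(1)}$. By the pigeonhole principle there are $x_1,y_1$ such that, with
\[
\varphi_x(y)=R(x,y_1+y)+\xi(x)\cdot y,
\]
the quantity $|\E_{y\in V'}e_p(\varphi_x(y))|$ is large for a large set of $x\in\Xi'\cap(x_1+V')$. The vanishing of $T$ means that these $\varphi_x$ have degree at most $2$ on $V'$ and all have the same bilinear form as their second difference. The radical $V$ of this bilinear form has codimension $K^{O(1)}$, since the exponential sums are large. Each $\varphi_x$ is constant on $V$, since they are nonzero.

In particular, the odd part of $\varphi_x$ vanishes on $V$. Write $P_j(y_1+\cdot)=F^j+Q^j+\ell^j+\text{const}$ as a sum of homogeneous parts. Then, for $y\in V$,
\[
-\xi(x)\cdot y=\sum_jc_j^2F^j_{21}(x,y)+\sum_jc_jQ^j_{11}(x,y)+\sum_j\big(F^j(y)+\ell^j(y)\big).
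\]
The last sum does not depend on $x$, and is linear on $V$ because all the other terms are. Passing to its kernel proves~\eqref{algebraic}.

By Lemma~\ref{cover}, there is a large set $H_0\subset\Xi$ on which every $\xi_i$ has a representation~\eqref{algebraic}. Take the system consisting of these $2r$ forms and the intersection $V$ of the $r$ subspaces. For $x\in H_0$, the difference of the two sides of~\eqref{algebraic} is linear in $y\in G$, so it depends only on $x$ and $y+V$. Hence, on each cell, $H_0(x)W_x(y)$ is a function of $x$ alone. Since $\E_{x,y}\,gH_0W_x$ is large, its average over some cell is large.
\end{proof}

\begin{proof}[Proof that $(\mathsf S_j)$ implies $(\mathsf S_j^+)$]
Put $\mu=M_r(f)$, where $r$ is a sufficiently large power of $K$, and suppose that $\E(f(y)-\mu-1/K)\Omega>e^{-K}$. Lemma~\ref{absorb}, applied with $g_0=(f-\mu-1/K)/3$, gives a set $H$ and a cell $\cC$ such that
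\begin{equation}\label{oncell}
\E_{(x,y)\in\cC}\big(f(y)-\mu-1/K\big)J_1(y+c_1x)J_2(y+c_2x)H(x)\geq e^{-K_1}.
\end{equation}
Here $K\leq K_1\leq K^{O(1)}$, and $K_1$ also bounds the weight and codimension of $\cC$. Let $r_1\geq2K_1$ be the complexity given by $(\mathsf S_j)$ for the parameter $2K_1$, and let $m=\lceil r_1^{C_2+1}\rceil$. By Lemma~\ref{split} and averaging, we may assume that $\cC$ is $m$-regular, of weight at most $K_1$ and codimension $K^{O(1)}$.

Use Lemma~\ref{lift} with both of its parameters $r$ and $K$ equal to $r_1$. Its conclusion would give a variety $X_\cC\cap Y\cap W$ of complexity $K^{O(1)}\leq r$ on which $f$ has average greater than $\mu$, which is impossible. So $M_{r_1}(f_\theta)\leq\mu+1/r_1$ with probability at least $1-e^{-r_1}$. On these frames, $(\mathsf S_j)$ in $\F_p^m$ shows that the function in~\eqref{oncell} has average at most $e^{-2K_1}$ over the points $(x+a\cdot u,y+b\cdot u)$. By Lemma~\ref{equi}, the left side of~\eqref{oncell} is then $O(e^{-2K_1})$. This is a contradiction, as we may take $K_1$ to be larger than any given constant.
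\end{proof}

\subsection{Four linear forms}

\begin{proof}[Proof that $(\mathsf S_1^+)$ implies $(\mathsf S_2)$]
Let $r$ be a sufficiently large power of $K$, and put $g=(f+2)/(M_r(f)+2)$. Then $1/3\leq g\leq3$ and $M_r(g)=1$. Use the variables $a=(y+c_1x)/(c_1-c_2)$ and $b=x-a$, so that $y=-c_2a-c_1b$. If $(\mathsf S_2)$ fails, then, after dilating the $J_i$,
\[
\E_{a,b}\big(g(-c_2a-c_1b)-1-\ve\big)H(a+b)J_1(a)J_2(b)\geq e^{-K}/3
\]
for $\ve=1/3K$ and some set $H$. Apply Lemma~\ref{flatten} to $\frac12(g-1-\ve)H$, with $K+2$ in place of $K$ and with $k=\lceil CK^3\rceil$ for a large constant $C$. After a translation, we may regard all functions as defined on the resulting subspace $V$. There $M_{r'}(g)\leq1$, where $r'=r-k^{O(1)}$. Put
\[
D_0=\nu_1*\nu_2,\qquad D(x)=\E_{a+b=x}\,g(-c_2a-c_1b)\nu_1(a)\nu_2(b).
\]
Then $\E\,H(D-(1+\ve)D_0)\gg e^{-K}$, so $D\geq(1+\ve)D_0$ on a set of density at least $e^{-O(K^2)}$. Also $D_0\geq1-3/k$ outside a set of density $3^{-k}$. Therefore, if $C$ is large,
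\begin{equation}\label{moment}
\E D^k\geq e^{-O(K^2)}(1+\ve)^k\geq100.
\end{equation}

For $h\in V^k$, put $g_h(y)=\prod_ig(y+(c_1-c_2)h_i)$, $\nu_{1,h}(a)=\prod_i\nu_1(a+h_i)$, and $\nu_{2,h}(b)=\prod_i\nu_2(b-h_i)$. These are bounded by $e^{O(kK^2)}$. Expand the moment, rescale, and apply Corollary~\ref{three} with parameter $k^2$. For some $r_1=k^{O(1)}$, this gives
\[
\E D^k=\E_h\E_{a,b}\,g_h(-c_2a-c_1b)\nu_{1,h}(a)\nu_{2,h}(b)\leq1+2\,\E_h\big[M^{\lin}_{r_1}(g_h)\,\E\nu_{1,h}\,\E\nu_{2,h}\big].
\]
Moreover, $\E_h[\E\nu_{1,h}\,\E\nu_{2,h}]=\E D_0^k\leq(1+1/k)^k\leq e$. Comparing with~\eqref{moment}, we see that $M^{\lin}_{r_1}(g_h)\geq2e$ for at least an $e^{-k^2}$-proportion of $h$.

Put $g'=g/(1+1/k)$ and dilate $h$ by $c_1-c_2$. We obtain affine subspaces or empty sets $W_h$ with
\[
\E_{h,y}\Big(\prod_{i=1}^kg'(y+h_i)-1\Big)W_h(y)\geq e^{-k^2}p^{-r_1}.
\]
The bracket equals $\sum_i(g'(y+h_i)-1)\prod_{j<i}g'(y+h_j)$. Choose the best $i$, and then the best values of the $h_j$ with $j\neq i$. Substitute $h_i=-x$ and replace $y$ by $y+x$. This gives
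\[
\E_{x,y}(g'(y)-1)J(y+x)W_x'(y)\geq\exp(-k^{O(1)}),
\]
where $J=3^{-k}\prod_{j<i}g'(\cdot+h_j)$ takes values in $[0,1]$ and each $W'_x$ is an affine subspace or empty. But $M_{r'}(g'-1)\leq-1/(k+1)$. If $r$ is a large enough power of $K$, this contradicts $(\mathsf S_1^+)$ for $(g'-1)/2$.
\end{proof}

This completes the proof of Theorem~\ref{comparison}.

\section{Pseudorandomization}\label{pseudo}

We choose the cell and the labeling together by maximizing one functional. It rewards density, good approximation of $S$, and low entropy of the labels, and it charges for cubic, quadratic, and linear conditions at decreasing rates.

\begin{proof}[Proof of Lemma~\ref{regularity}]
Put $\delta=\eta^2B^{-2}$. Given a labeling of length $k$ and probability distributions $\beta_0,\beta_1,\beta_2$ on $\{0,1\}^k$ whose values are all at least $B^{-2}2^{-k}$, define the \emph{score}
\[
\Theta(x,y)=\frac4\sigma S(x,y)-(S-S^\sharp)(x,y)^2+\eta^2\sum_{i=0}^2\log\beta_i(\lambda_i(y+ix)).
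\]
There is $R=B^{O(1)}$, which we may take to be larger than any given constant, such that $|\Theta|\leq R/4$ whenever $k\leq\eta^{-3}$. Choose $K=B^{O(1)}$ so that
\begin{equation}\label{Kchoice}
R/K\leq\delta\qquad\text{and}\qquad R\,4^{\eta^{-3}}(ep)^Be^{-K}\leq\delta.
\end{equation}
Then define, in this order,
\[
r=K^{C_1},\qquad d_0=\frac r{\eta\delta},\qquad w_0=\frac{d_0}{\eta\delta},\qquad m=\lceil w_0^{C_2+1}\rceil.
\]
All of these are $B^{O(1)}$. Over all scores and all $m$-regular cells $\cC$, maximize
\[
\Psi=\E_\cC\Theta-\eta^2k-\delta\Big(\frac dr+\frac w{d_0}+\frac{\codim V}{m^6}\Big),
\]
where $d$, $w$, and $V$ are the number of cubic forms, the weight, and the subspace of $\cC$. The cell $G\times G$ with $k=0$ has $\Psi=4-\sigma\geq3$, while always $\E_\cC\Theta\leq(4/\sigma)\E_\cC S\leq1/\eta$. So a maximizer exists, satisfies (1), and has
\[
k\leq\eta^{-3},\qquad d\leq d_0,\qquad w\leq w_0,\qquad\codim V\leq m^6/\eta\delta.
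\]

Enlarge the system of $\cC$ by adding forms of total weight at most $d_0$, at most $2r$ of them cubic, and by increasing the codimension by at most $m$. Call a nonempty union $\cC'$ of cells of such a system \emph{admissible}. Split $\cC'$ by Lemma~\ref{split}, and use maximality on each piece. For every score $\Theta'$, of length $k'$ say, we get
\begin{equation}\label{maximal}
\E_{\cC'}\Theta'\leq\E_\cC\Theta+\eta^2(k'-k)+O(\delta).
\end{equation}

\emph{Proof of (2) and (3).} Given sets $U_0,U_1,U_2\subset G$, append their indicator functions to the labels, with a sign $\epsilon$, and divide each value of $\beta_i$ equally between its two extensions. The new score is at least
\[
\Theta+2\eta\epsilon(S-S^\sharp)\prod_iU_i(y+ix)-O(\eta^2).
\]
So~\eqref{maximal} gives, for admissible $\cC'$,
\begin{equation}\label{cut}
2\eta\Big|\E_{(x,y)\in\cC'}(S-S^\sharp)(x,y)\prod_iU_i(y+ix)\Big|\leq\E_\cC\Theta-\E_{\cC'}\Theta+O(\eta^2).
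\end{equation}
Taking $\cC'=\cC$ proves (2) for sets, and hence for $[0,1]$-valued functions by multilinearity.

Let $\cN$ be the set of $(x,y,z)\in\cC\times V$ at which all entries involving $z$ vanish. By Lemma~\ref{equi}, it suffices to prove (3) with $(x,y,u_1)$ replaced by a uniform element of $\cN$. In terms of $v=x+z$, the set $\cN$ is defined by prescribing the cosets of $x,y,v$ and all entries at $(x,y,v)$. Fix $x$. The nonconstant entries are then of three kinds: entries of listed forms at $(v,y)$; entries at $(v,y)$ of $F_{21}(\cdot,x)$, for listed cubic $F$; and values at $v$ or $y$ of one linear form for each listed form. So, conditionally on $x$, the point $(v,y)$ is uniform on an admissible set $\cC_x$. Also $S(x,y+iz)=U_i(y+iv)$, where $U_i=S(x,\cdot-ix)$.

Apply~\eqref{cut} to $\cC_x$ and average over $x$. The point $(v,y)$ has the same distribution as $(x,y)$, so $\E_x\E_{\cC_x}\Theta=\E_\cC\Theta+O(Rp^{-m})$. This proves (3).

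\emph{Proof of (4).} Let $\omega=(\lambda_1,\lambda_2,\tau,t)$, which takes at most $4^k(ep)^B$ values. We will show that the mutual information $I(\lambda_0;\omega)$ is $O(B^{-2})$.

For each value $o$ of $\omega$, let $\beta^o$ be the mixture of the conditional distribution of $\lambda_0$ given $\omega=o$ and the uniform distribution, with weights $1-B^{-2}$ and $B^{-2}$. Let $\overline\Theta(y)$ be the average of $\Theta(x,y)$ over those $x$ with $(x,y)\in\cC$, or zero if there are none. Put
\[
f^o(y)=\overline\Theta(y)+\eta^2\log\frac{\beta^o(\lambda_0(y))}{\beta_0(\lambda_0(y))}.
\]
We may suppose that $R$ was chosen so that $|f^o|\leq R$. The function $f^o$ is the conditional expectation on $\cC$, given $y$, of the score in which $\beta_0$ is replaced by $\beta^o$.

Let $Y$ be a variety of complexity at most $2r$, and $W$ an affine subspace of codimension at most $w_0^{C_2}$. Splitting the equations of $Y$ into homogeneous parts shows that $\{(x,y)\in\cC:y\in Y\cap W\}$ is empty or admissible. By~\eqref{maximal}, there is $\mu=\E_\cC\Theta+O(\delta)$, independent of $o,Y,W$, such that $\E_{(x,y)\in\cC}(f^o(y)-\mu)Y(y)W(y)\leq0$. By Lemma~\ref{equi}, the corresponding average over $X_\cC$ is at most $O(Rp^{-m})$. So the conclusion of Lemma~\ref{lift}, for $f^o/R$ and $\mu/R$ with parameter $w_0$, is false. It follows that $M_r(f^o_\theta)\leq\mu+R/w_0$ with probability at least $1-e^{-w_0}$.

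For fixed $\theta$, the indicator function of the event $\omega=o$ has the shape $J_1(b+a)J_2(b+2a)W_a(b)$, where $W_a$ is a fiber of $\phi_{\theta,a}$ or is empty. Theorem~\ref{comparison}, applied in $\F_p^m$ and averaged over $\theta$, therefore gives
\[
\E\,f^o(y+b\cdot u)1_{\omega=o}\leq(\mu+2R/K)\,\PP(\omega=o)+O(Re^{-K}).
\]
Sum over $o$, and use~\eqref{Kchoice} and $\E\,\overline\Theta(y+b\cdot u)=\E_\cC\Theta+O(Rp^{-m})$. We obtain
\[
\E\log\beta^\omega(\lambda_0)-\E\log\beta_0(\lambda_0)\leq O(\delta/\eta^2)=O(B^{-2}).
\]
Writing $\mathrm H$ for Shannon entropy, the first expectation is at least $-\mathrm H(\lambda_0\mid\omega)+\log(1-B^{-2})$, and the second is at most $-\mathrm H(\lambda_0)$. Thus $I(\lambda_0;\omega)=O(B^{-2})$.

The shear $(x,y)\mapsto(x,y+ix)$ permutes the cells of every system and carries frames to frames. It turns $\lambda_i$ into a function of $y$, and the other two labels into functions of $y+c_1x$ and $y+c_2x$ with $c_1,c_2$ distinct and nonzero. It translates each $W_a$. So the same bound holds with $\lambda_1$ or $\lambda_2$ in the role of $\lambda_0$. The relative entropy of the joint distribution with respect to the product of the four marginals is
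\[
I(\lambda_0;\lambda_1,\lambda_2,\tau,t)+I(\lambda_1;\lambda_2,\tau,t)+I(\lambda_2;\tau,t)=O(B^{-2}),
\]
and (4) follows from Pinsker's inequality.
\end{proof}

\section{The counting argument}\label{counting}

\begin{proof}[Proof of Theorem~\ref{count}]
Let $\eta=c_0\sigma^{C_0+4}$ for a small constant $c_0>0$, and apply Lemma~\ref{regularity} with $B=\eta^{-20}$. Note that $|S^\sharp|\leq\eta k\leq\eta^{-2}$. Our aim is to bound from below
\[
\Lambda=\E_\theta\,S(x+u_1,y)\prod_{i=0}^2S(x,y+iu_1).
\]
For fixed $\theta$ and $a$, let $g_{i,j}(b)$ be the value of $S(x',y')\lambda_{i,j}(y'+ix')$ at $(x',y')=(x+a\cdot u,y+b\cdot u)$. For every nonzero $z\in\F_p^m$, the triple $(x+a\cdot u,y+b\cdot u,z\cdot u)$ is distributed as $(x,y,u_1)$. So part (3) of the lemma and the definition of $S^\sharp$ give
\begin{equation}\label{step1}
\Lambda=\eta\sum_{j=1}^k\epsilon_j\,\E_{\theta,a}\Lambda_3(g_{0,j},g_{1,j},g_{2,j})+O(\eta).
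\end{equation}

We next replace the columns by a bounded amount of Fourier data. Recall that, for $1$-bounded functions, $|\Lambda_3|$ is at most the largest modulus of a Fourier coefficient of any one argument. Put $\ve=\eta^3$ and $q=\lceil3\eta^{-9}\rceil$. For each $(\theta,a)$, Parseval's identity shows that there are at most $q$ characters at which some $g_{i,j}$ has a coefficient of modulus at least $\ve$. Choose a linear surjection $\phi_{\theta,a}:\F_p^m\to\F_p^q$ through which they all factor. Let $g'_{i,j}:\F_p^q\to[0,1]$ be obtained by averaging $g_{i,j}$ over the fibers of $\phi_{\theta,a}$.

Let $\tau(\theta,a)$ record, for every $i$ and $j$, the positions of the Fourier coefficients of $g'_{i,j}$ of modulus at least $\ve$, and their values rounded to a grid of mesh $\ve$. Then $\tau$ takes at most $\exp(O(q^2))\leq e^B$ values. The variable $t=\phi_{\theta,a}(b)$ is uniform and independent of $(\theta,a)$. From now on, regard $S$ and the labels as random variables, evaluated at $(x+a\cdot u,y+b\cdot u)$, and put
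\[
\overline g_{i,j}(\tau,t)=\E[S\lambda_{i,j}\mid\tau,t].
\]
The function $\overline g_{i,j}(\tau,\cdot)$ is the average of the $g'_{i,j}$ with the given value of $\tau$. Its Fourier coefficients are therefore within $2\ve$ of those of each such $g'_{i,j}$. Replacing $g$ by $g'$ and then by $\overline g$ changes each $\Lambda_3$ in~\eqref{step1} by $O(\ve)$. Since $k\ve\leq1$, we get
\begin{equation}\label{step2}
\Lambda=\eta\sum_{j=1}^k\epsilon_j\,\E_\tau\E_{t,z\in\F_p^q}\prod_{i=0}^2\overline g_{i,j}(\tau,t+iz)+O(\eta).
\end{equation}

Now we use independence. For $l=(l_0,l_1,l_2)\in(\{0,1\}^k)^3$, define
\[
\sigma_i(l_i,\tau,t)=\E[S\mid\lambda_i=l_i,\tau,t]\quad(i=0,1,2),\qquad\sigma_3(l)=\E[S\mid\lambda=l],
\]
with the value zero on null events, and put
\[
D(l)=\E_\tau\E_{t,z}\prod_{i=0}^2\sigma_i(l_i,\tau,t+iz).
\]
Let $\E_l$ denote the average in which the $l_i$ are independent and distributed as the $\lambda_i$. By part (4), $\overline g_{i,j}(\tau,t)$ is within $O(1/B)$ of $\E_{l_i}l_{i,j}\sigma_i(l_i,\tau,t)$ in $L^1$. Insert this into~\eqref{step2}, regarding $S^\sharp$ as a function of the labels. Using part (4) again,
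\[
\Lambda=\E_l\,S^\sharp(l)D(l)+O(\eta)=\E\,S^\sharp(\lambda)D(\lambda)+O(\eta).
\]
The function $D(\lambda)$ is an average of products of the kind in part (2), and our random point is within $O(p^{-m})$ of uniform on $\cC$. So we may replace $S^\sharp$ by $S$ in the last expression, and then $S$ by $\sigma_3(\lambda)$. One more use of part (4) yields
\begin{equation}\label{step3}
\Lambda=\E_l\E_\tau\E_{t,z}\,\sigma_3(l)\prod_{i=0}^2\sigma_i(l_i,\tau,t+iz)+O(\eta).
\end{equation}

Let $\Gamma$ be the set of $(l,\tau,t)$ at which $\sigma_0,\dots,\sigma_3$ are all at least $\sigma/16$. Each $\sigma_i$ is a conditional expectation of $S$, so $\PP(S=1,\ \sigma_i<\sigma/16)\leq\sigma/16$. By part (1), $\PP(S=1)\geq\sigma/2$, and hence $\PP((\lambda,\tau,t)\in\Gamma)\geq\sigma/4$. By part (4), the sections $\Gamma_{l,\tau}\subset\F_p^q$ have density at least $\sigma/8$ on average under $\E_l\E_\tau$. Theorem~\ref{capset} and Jensen's inequality now show that the main term in~\eqref{step3} is at least
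\[
(\sigma/16)^4\,\E_l\E_\tau\,\Lambda_3(\Gamma_{l,\tau},\Gamma_{l,\tau},\Gamma_{l,\tau})\gg\sigma^{C_0+4}.
\]
Thus $\Lambda\geq\eta$ if $c_0$ is small enough.

Finally, by Lemma~\ref{equi}, the triple $(x,y,u_1)$ is within $O(p^{-m})$ of uniform on a set of size at least $p^{-O(m)}|V|^3$. So $S$ contains~\eqref{Lshape} for at least $\frac\eta2p^{-O(m)}|V|^3$ triples. As $m$ and $\codim V$ are at most $(2/\sigma)^{O(1)}$, this proves Theorem~\ref{count}, and with it Theorem~\ref{main}.
\end{proof}

\end{document}
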